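\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sya}{\mathsf a}
\newcommand{\syb}{\mathsf b}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Waves on perturbations of Kerr--de Sitter]{Boundedness, Morawetz estimates and instability\\ on perturbations of subextremal Kerr--de Sitter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Klein--Gordon equation for an arbitrary metric which is uniformly close to a subextremal Kerr--de Sitter metric. The perturbation need not have any symmetry or decay in time. We prove exponential decay with the loss of one derivative, and we determine the top order energy growth up to constants: the largest possible amplification of the $k$-th energy between two times is comparable to the $(2k-1)$-th power of the largest blueshift of a null geodesic. A weighted Morawetz estimate also holds. For $0\le\mu^2\le\sqrt2\Lambda$ these results are unconditional in the full subextremal range.

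It follows that energy boundedness on Kerr--de Sitter survives all small stationary perturbations if and only if no trapped null geodesic is orthogonal to $\partial_t$. When the two ergoregions overlap, an open and dense set of small stationary perturbations is unstable: some finite energy solutions grow exponentially, and so do the high derivatives of generic smooth solutions.
\end{abstract}

\maketitle

\section{Introduction}

The rotating black holes of the vacuum equation $Ric[g]=\Lambda g$, with $\Lambda=3/l^2>0$, are described by the Kerr--de Sitter metrics $g_0=g_{a,M,l}$. The parameters are subextremal if
\[
\Delta(r)=(r^2+a^2)\Big(1-\frac{r^2}{l^2}\Big)-2Mr
\]
has four distinct real roots. The largest two, $r_+<\bar r_+$, give the event horizon and the cosmological horizon. We put $\Delta_{\max}=\max_{[r_+,\bar r_+]}\Delta$. This paper concerns the equation
\begin{equation}\label{KG}
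\Box_g\psi-\mu^2\psi=0,\qquad \mu^2\ge0,
\end{equation}
for metrics $g$ close to $g_0$.

For $g=g_0$, Mavrogiannis \cite{M1} proved boundedness and Morawetz estimates without loss of derivatives, assuming mode stability. His proof uses Carter's separation of variables. It has to deal with a feature that Kerr does not have: if $\Delta_{\max}\le a^2$, the ergoregions of the two horizons meet, and some trapped null geodesics are orthogonal to $\partial_t$. Hintz \cite{H26} has since proved mode stability in the full subextremal range for $\mu^2\le\sqrt2\Lambda$.

We ask whether these estimates come from the geometry of the black hole or from its symmetries, and we answer the question on a whole neighbourhood of $g_0$ in the space of metrics. Decay with a loss of derivatives always persists. Boundedness persists exactly when it holds for light rays. The $\partial_t$-orthogonal trapping, which is harmless for $g_0$, causes an exponential instability for generic stationary $g$.

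\subsection{Previous results}
Boundedness and Morawetz estimates go back to \cite{DR} for Schwarzschild--de Sitter and to \cite{DRS} for subextremal Kerr. Vasy \cite{V} developed a Fredholm theory on Kerr--de Sitter under hypotheses which include $\Delta_{\max}>a^2$. Petersen and Vasy \cite{PV} reached the full subextremal range by adding a multiple of the axial Killing field to $\partial_t$. Together with \cite{H26} this gives exponential decay for $g_0$. See \cite{M2} for another route to exponential decay, and \cite{HPV} for conditional nonlinear stability.

The results for perturbed metrics that we know of require the perturbation to be stationary, as in the high frequency analysis of \cite{WZ,D15}, or to decay in time, as in \cite{H21} and, for Kerr, in \cite{LT,MaS}. Small non-decaying first order terms, which leave the geodesics unchanged, are treated in \cite{HK}. In the opposite direction, Sbierski \cite{S} showed that the energy of a Gaussian beam follows the energy of its null geodesic. This is the lower bound in \eqref{twosided} below. Our upper bound is its converse.

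\subsection{The rough version of the theorems}
Let $E_k[\psi](t)$ be the non-degenerate energy with $k$ derivatives on a spacelike slice through both horizons. Let $B(t,s)$ be the largest factor by which the energy of a null geodesic of $g$ is multiplied between the times $s$ and $t$.

\begin{theorem*}[rough version]
Let $g_0$ be subextremal, $0\le\mu^2\le\sqrt2\Lambda$ and $k\ge1$. Let $g-g_0$ be uniformly small, together with sufficiently many derivatives.
\begin{enumerate}
\item Solutions of \eqref{KG} with $H^k$ data converge exponentially to a constant in $H^{k-1}$. Moreover
\[
\sup_\psi\frac{E_k[\psi](t)}{E_k[\psi](s)}\sim B(t,s)^{2k-1}\qquad\text{uniformly in }s\le t,
\]
and a Morawetz estimate with the weight $B^{1-2k}$ holds away from trapping.
\item $B$ is bounded if $g$ is stationary and axisymmetric. It is bounded for every stationary $g$ if and only if $\Delta_{\max}>a^2$.
\item If $\Delta_{\max}<a^2$, then $B$ grows exponentially for an open and dense set of stationary $g$. For these metrics, the high derivatives of generic smooth solutions grow exponentially.
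\end{enumerate}
\end{theorem*}

The case $\Delta_{\max}<a^2$ occurs for rotating black holes close enough to the Nariai limit $r_+=\bar r_+$. Part (3) shows that the hypothesis $\Delta_{\max}>a^2$ of \cite{V} marks a real threshold once axisymmetry is given up.

\begin{remark}
We do not require $g$ to solve Einstein's equation, so (3) does not conflict with the nonlinear stability of $g_0$. For larger masses our theorems hold under the condition (MS) of Section~\ref{s:thm}. For $g=g_0$ we recover energy boundedness as in \cite{M1}. The Morawetz estimate of \cite{M1} is finer than ours inside the photon region.
\end{remark}

\subsection{Discussion of the proof}
The covectors which come from the trapped set form a hypersurface $\Gamma^u$ in phase space. Its images $\Gamma_n$ under the flow of $g$ stay uniformly smooth. We commute with a defining function $\Phi_n$ of $\Gamma_n$. For stationary problems this idea, with the uncertainty principle that accompanies it, is due to Dyatlov \cite{D16}. It also underlies the operator $\mathcal G$ of \cite{HK,M2}. We obtain a contraction up to a compact error. Following the method of Hennion \cite{He} and Keller--Liverani \cite{KL} for transfer operators, we then use mode stability of $g_0$ alone to get decay for $g$.

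The same estimate shows that the top order energy is carried by $\Gamma_n$, up to exponentially small errors. On $\Gamma_n$ the backward flow has very small Lyapunov exponents. We can therefore use the initial energy of a ray as a multiplier, and its derivatives grow too slowly to compete with those errors.

If $\Delta_{\max}<a^2$, the $\partial_t$-orthogonal trapped geodesics fill a torus. Generically the flow on this torus has an attracting closed orbit, and along it the frequency grows exponentially. The same mechanism produces the attractors of internal waves in fluids \cite{CS,DZ}.

\subsection{Outline}
Sections~\ref{s:geo} and~\ref{s:pre} contain preliminaries, and Section~\ref{s:thm} states the theorems. Theorem~\ref{T1} is proved in Sections~\ref{s:decay} and~\ref{s:energy}, Theorem~\ref{T2} in Section~\ref{s:T2}, and Theorem~\ref{T3} in Section~\ref{s:T3}. Appendix~\ref{s:app} treats the geodesic flow of $g_0$.

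\section{The Kerr--de Sitter spacetime and its perturbations}\label{s:geo}

\subsection{The metric}
Put $\Xi=1+a^2/l^2$, $\Delta_\theta=1+a^2l^{-2}\cos^2\theta$ and $\rho^2=r^2+a^2\cos^2\theta$. We use coordinates $(t,r,\theta,\varphi)$ which are regular at both future horizons. For a covector $\zeta=-\omega\,dt+\xi_rdr+\xi_\theta d\theta+m\,d\varphi$,
\begin{gather}
\rho^2g_0^{-1}(\zeta,\zeta)=\Delta\xi_r^2+2fK\xi_r+\frac{f^2-1}{\Delta}K^2+\mathcal K,\label{dual}\\
K=(r^2+a^2)\omega-a\Xi m,\qquad \mathcal K=\Delta_\theta\xi_\theta^2+\frac{(\Xi m-a\omega\sin^2\theta)^2}{\Delta_\theta\sin^2\theta}.\notag
\end{gather}
Here $f(r)$ is smooth, $f(r_+)=-1$, $f(\bar r_+)=1$, and $(1-f^2)/\Delta>a^2/(r^2+a^2)^2$, so that the level sets of $t$ are spacelike \cite[Remark 1.1]{PV}. We may and do take $f=0$ near the interval $[R^-,R^+]$ of Proposition~\ref{p:geo}. There the coordinates are those of Boyer and Lindquist.

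Fix a small $\delta>0$ and put
\[
\Sigma_j=[r_+-j\delta,\bar r_++j\delta]\times\mathbb S^2\quad(1\le j\le4),\qquad \Sigma=\Sigma_1,\qquad\mathcal M=\R\times\Sigma .
\]

\subsection{Perturbations}
A smooth metric $g$ on $\mathcal M$ is an \emph{$\epsilon$-perturbation} if $\|g-g_0\|_{C^N(\mathcal M)}<\epsilon$. The norm is uniform in $t$, and $N$ is fixed below.

Embed $\Sigma_4$ in the closed manifold $X=\mathbb S^1\times\mathbb S^2$, with a fixed product metric defining $|\xi|$, $dx$ and the Laplacian $\Delta_X$. Extend $g_0$ to a stationary metric on $\R\times X$ with spacelike slices. Extend $g-g_0$ by a bounded extension operator in $r$. Since $dr$ is timelike beyond the horizons, there is a $T_0$ such that for small $\epsilon$
\begin{equation}\label{causal}
\text{past directed causal curves starting over $\Sigma_j$ stay there, and are over $\Sigma^\circ$ after time $T_0$.}
\end{equation}
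In particular the extensions do not affect solutions on $\mathcal M$.

\subsection{Null geodesics and the blueshift}
Write $g=-\mathcal N^2dt^2+\bar g(dx+\beta\,dt,dx+\beta\,dt)$. Future directed null geodesics, parametrized by $t$, are the orbits of the Hamiltonian
\[
h(t,x,\xi)=\mathcal N|\xi|_{\bar g}-\beta\cdot\xi
\]
on $T^*X\setminus0$. Let $\kappa_{t,s}$ be its flow from time $s$ to time $t$. For $g_0$ we write $h_0=\omega$ and $\kappa^0_{t-s}$. For $z=(x,\xi)$ put $|z|=|\xi|$. This is comparable to the energy measured by the normal to the slice. The \emph{blueshift} is
\[
B(t,s)=\sup_{z\in T^*\Sigma\setminus0}\frac{|z|}{|\kappa_{s,t}z|},\qquad s\le t .
\]
Clearly $B(t,s)\sim B(t,s')$ when $|s-s'|$ is bounded. Distances between cones and $C^j$ norms of homogeneous functions are measured in $S^*X$.

The next proposition is proved in Appendix~\ref{s:app}. Most of it is known in other forms \cite{V,D15,PV,M1}.

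\begin{proposition}\label{p:geo}
The flow $\kappa^0_t$ has the following properties over $\Sigma_4$.
\begin{enumerate}
\item[(G1)] The points $z$ for which $|\kappa^0_{-t}z|$ is bounded for $t\ge0$ form a closed smooth conic hypersurface $\Gamma^u$. On it $|\kappa^0_{-t}z|\sim|z|$ uniformly. As $t\to\infty$, $\kappa^0_{-t}\Gamma^u$ shrinks uniformly to the trapped set $\Gamma$. This is a symplectic cone of dimension $4$ lying over an interval $[R^-,R^+]\subset(r_+,\bar r_+)$.
\item[(G2)] There is a smooth complex function $\Phi$ of degree $1$ which is real near $\Gamma^u$, vanishes simply on $\Gamma^u$, and vanishes nowhere else. Near $\Gamma$ there is a real function $\phi$ of degree $0$ with $\phi=0$ and $\{\Phi,\phi\}>0$ on $\Gamma$.
\item[(G3)] For each $p>-1$ there are $C,\nu>0$ such that $|\kappa^0_tz|^p|\Phi(\kappa^0_tz)|\le Ce^{-\nu t}|z|^p|\Phi(z)|$ whenever $t\ge0$ and $\kappa_t^0z$ lies over $\Sigma_4$.
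\item[(G4)] For all $j$ and $\eta>0$, the map $\kappa^0_{-t}$ of $\Gamma^u/\R_+$ has $C^j$ norm $O(e^{\eta t})$ as $t\to\infty$. The manifold $\Gamma/\R_+$ is $j$-normally hyperbolic for every $j$, with one stable and one unstable direction.
\item[(G5)] On $\Gamma^u$ we have $(\omega,m)\neq0$, and $\omega\ne0$ if $\Delta_{\max}>a^2$. The set $\Gamma$ contains a circular equatorial orbit, which can be chosen with $\omega=0$ if $\Delta_{\max}=a^2$. If $\Delta_{\max}<a^2$, then $Z_0=\Gamma\cap\{\omega=0\}$ is the cone over a $2$-torus. On $Z_0$ we have $m\neq0$, and $d\omega|_\Gamma,dm|_\Gamma$ are independent. The projection of this torus to $X$ has rank $2$ somewhere.
\end{enumerate}
\end{proposition}

\section{Preliminaries for the Klein--Gordon equation}\label{s:pre}

It suffices to consider real solutions. We use the standard pseudodifferential calculus on $X$, including the sharp G\aa rding inequality and Egorov's theorem \cite{Ho,T}. Symbols are homogeneous in $\xi$ and are cut off near $\xi=0$ when quantized.

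Once $k$ is fixed, only finitely many orders occur. Each estimate of the calculus then involves at most $N_0-1$ derivatives of the symbols, where $N_0$ depends on $k$ but not on the length of the time interval. We fix $N$ much larger than $N_0$. Constants are uniform over all $\epsilon$-perturbations with $\epsilon$ small.

\subsection{Reduction to a half wave equation}
Let $\sqrt{\bar g}\,dx$ be the volume form of $\bar g$ and put $\pi=\sqrt{\bar g}\,\mathcal N^{-1}(\partial_t-\beta\cdot\nabla)\psi$. Choose a real, self-adjoint, invertible operator $\mathcal D_t\in\Psi^{1/2}$ with principal symbol $(\sqrt{\bar g}\,|\xi|_{\bar g})^{1/2}$, which differs by $O(\epsilon)$ from a stationary choice for $g_0$. Define
\[
J_t(\psi,\pi)=\mathcal D_t\psi+i\mathcal D_t^{-1}\pi,\qquad \|u\|_\sigma=\|u\|_{H^{\sigma-1/2}(X)} .
\]
Then $\|J_t(\psi,\pi)\|_\sigma\sim\|\psi\|_{H^\sigma}+\|\pi\|_{H^{\sigma-1}}$. Let $U(t,s)$ be the real-linear evolution of $u=J_t(\psi,\pi)$ under \eqref{KG}.

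\begin{lemma}\label{l:half}
For bounded $t-s$, the operator $U(t,s)$ equals the unitary propagator of $\partial_t+iH(t)$ up to an operator which gains one derivative. Here $H(t)\in\Psi^1$ is symmetric with principal symbol $h$.
\end{lemma}

\begin{proof}
To principal order, \eqref{KG} is the system
\[
\partial_t\psi=\beta\cdot\nabla\psi+\mathcal N\pi/\sqrt{\bar g},\qquad \partial_t\pi=\beta\cdot\nabla\pi+\mathcal N\sqrt{\bar g}\,\Delta_{\bar g}\psi .
\]
Hence $\partial_tu=-iHu+S\bar u$ with $\sigma(H)=h$ and $S\in\Psi^0$. The evolution preserves the symplectic form $\operatorname{Im}\langle u,u'\rangle$, so $H$ is symmetric. Let $S'\in\Psi^{-1}$ have symbol $i\sigma(S)/(h(\xi)+h(-\xi))$. Then $(\partial_t+iH)(u+S'\bar u)$ is given by operators of order $-1$ applied to $u$ and $\bar u$. Duhamel's formula concludes the proof.
\end{proof}

\subsection{The cut-off propagator}
Fix $0\le\chi,\tilde\chi\le1$ in $C_c^\infty(\Sigma_2^\circ)$, with $\chi=1$ on $\Sigma_{3/2}$ and $\tilde\chi=1$ on $\supp\chi$. Put
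\[
A(t,s)=J_t\,\chi\,J_t^{-1}U(t,s),
\]
and write $A^0(t-s)$ when $g=g_0$. By \eqref{causal}, $A(t'',t')A(t',s)=A(t'',s)$ if $t''-t'\ge T_0$.

Let $Q(\sya,u)=\operatorname{Re}\langle\Op(\sya)u,u\rangle$ and $\kappa=\kappa_{t,s}$. Lemma~\ref{l:half}, Egorov's theorem and Duhamel's formula give the following, with constants depending on an upper bound for $t-s$:
\begin{align}
\|\Op(\sya)A(t,s)u\|_\sigma&\le\|\Op(\sya')u\|_\sigma+C\|\sya\|_{C^{N_0}}\|u\|_{\sigma+d-1}&&(\deg\sya=d),\label{eg1}\\
\big|Q(\sya,A(t,s)u)-Q((\chi^2\sya)\circ\kappa,u)\big|&\le C\|\sya\|_{C^{N_0}}\|u\|_k\|u\|_{k-1}&&(\deg\sya=2k-1),\label{eg2}\\
\|(A(t,s)-A^0(t-s))u\|_{\sigma-1}&\le C\epsilon\|u\|_\sigma .\label{close}
\end{align}
In \eqref{eg1}, $\sya'=|\xi|^{1/2-\sigma}\,(\chi|\xi|^{\sigma-1/2}\sya)\circ\kappa$.

\section{The detailed version of the theorems}\label{s:thm}

We use mode stability only for $g_0$, and only in the following qualitative form.
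\begin{quote}
(MS)\quad For $g=g_0$, every smooth solution of \eqref{KG} on $[0,\infty)\times\Sigma_4$ satisfies $(\psi,\partial_t\psi)\to(c,0)$ in $H^1\times L^2$ as $t\to\infty$. Here $c$ is a constant, and $c=0$ if $\mu^2>0$.
\end{quote}
By \cite[Theorem 1.4]{H26}, which uses \cite{PV}, smooth solutions converge in this way, exponentially and with all derivatives, for all subextremal parameters and all $0\le\mu^2\le\sqrt2\Lambda$. So (MS) holds in that range.

Put
\[
E_k[\psi](t)=\|\nabla_x\psi(t)\|^2_{H^{k-1}(\Sigma)}+\|\partial_t\psi(t)\|^2_{H^{k-1}(\Sigma)}+\mu^2\|\psi(t)\|^2_{L^2(\Sigma)} .
\]
Let $E_k'$ be the same quantity on $\Sigma'=\Sigma\setminus\{R^--\delta<r<R^++\delta\}$. In all three theorems, $g_0$ is subextremal and (MS) holds.

\begin{maintheorem}\label{T1}
For every integer $k\ge1$ there are $N,\epsilon,\alpha,C>0$ such that the following holds for all $\epsilon$-perturbations and all $s\le t$. Every solution of \eqref{KG} on $[s,\infty)\times\Sigma$ satisfies
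\begin{equation}\label{decay}
\|\psi(t)-c\|_{H^{k-1}(\Sigma)}+\|\partial_t\psi(t)\|_{H^{k-2}(\Sigma)}\le Ce^{-\alpha(t-s)}E_k[\psi](s)^{1/2}
\end{equation}
for a constant $c$, which is zero if $\mu^2>0$. Moreover
\begin{gather}
C^{-1}B(t,s)^{2k-1}\le\sup_\psi\frac{E_k[\psi](t)}{E_k[\psi](s)}\le C\,B(t,s)^{2k-1},\label{twosided}\\
\int_s^\infty B(\tau,s)^{1-2k}\,E_k'[\psi](\tau)\,d\tau\le C\,E_k[\psi](s).\label{mor}
\end{gather}
In particular, the energy is uniformly bounded if and only if $B$ is bounded, and then \eqref{mor} holds without the weight.
\end{maintheorem}

In the next two theorems $N$ is large and $\epsilon$ is small.

\begin{maintheorem}\label{T2}
\textup{(i)} Every $\epsilon$-perturbation satisfies
\[
B(t,s)\le C\exp\Big(C\int_s^t\big(\|\partial_tg\|_{C^0(\Sigma)}+\|\partial_\varphi g\|_{C^0(\Sigma)}\big)d\tau\Big).
\]
If $\Delta_{\max}>a^2$, the term $\partial_\varphi g$ can be omitted.

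\textup{(ii)} There are tensors $g_1,g_2$, bounded with all derivatives, such that for every smooth $b(t)$ with small $C^N$ norm the metric $g=g_0+bg_1+b^2g_2$ satisfies $B(t,s)\ge C^{-1}\exp\int_s^tb$. If $\Delta_{\max}=a^2$, then $g_1,g_2$ can be taken stationary.
\end{maintheorem}

Thus integrable decay of a perturbation guarantees boundedness, and for no value of the parameters can integrability be dropped.

\begin{maintheorem}\label{T3}
Let $\Delta_{\max}<a^2$. The stationary $\epsilon$-perturbations contain a $C^N$-open and $C^\infty$-dense subset $\mathcal O$ such that for $g\in\mathcal O$:
\begin{enumerate}
\item[(i)] $B(t,0)\ge C_g^{-1}e^{\beta_0t}$ for some $\beta_0>0$. For each $\beta_1<\beta_0$, some finite energy solution has $\limsup_{t\to\infty}e^{-\beta_1t}E_1[\psi](t)=\infty$.
\item[(ii)] For a residual set of $C^\infty$ data and every $\lambda_0>0$, there is a $j$ with $\limsup_{t\to\infty}e^{-\lambda_0t}E_j[\psi](t)=\infty$.
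\end{enumerate}
\end{maintheorem}

By Theorem~\ref{T3}(ii), the dependence of $\epsilon$ on $k$ in Theorem~\ref{T1} cannot be removed.

\section{Proof of the decay estimate of Theorem~\ref{T1}}\label{s:decay}

Fix $s$ and put $t_n=s+nT$, with $T\ge T_0$ large. Put $p=k-\frac32>-1$, so that $\|u\|_{k-1}=\|u\|_{H^p}$.

\subsection{The outgoing hypersurfaces}

\begin{lemma}\label{l:graph}
If $T$ is large and then $\epsilon$ is small, the sets $\Gamma_n=(\kappa_{t_n,s}\Gamma^u)\cap T^*\Sigma_3$ are conic hypersurfaces which are $O(\epsilon)$-close to $\Gamma^u$ in $C^{N_0}$, uniformly in $n\ge0$.
\end{lemma}

\begin{proof}
Use tubular coordinates $(y,w)$ on $S^*X$, with $y\in\Gamma^u/\R_+$ and $w=\Phi/|\xi|$. Outside $\Sigma^\circ$ the flow is transversal to the level sets of $r$, so we can arrange that $r$ depends only on $y$ there. Let $Y$ be the part of $\Gamma^u/\R_+$ over $\Sigma_3$. For $y$ near $\kappa^0_{-T}Y\subset Y^\circ$ and small $w$, write
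\[
\kappa^0_T(y,w)=(F(y,w),\,wG(y,w)).
\]
The function $G(\kappa^0_{-T}y,0)$ is the exponential of the integral of a fixed smooth function along the past orbit of $y$. It is $O(e^{-\nu T})$ by (G1) and (G3). By (G4), its $C^{N_0}$ norm is $O(e^{-\nu T/2})$, and composition with $\kappa^0_{-T}$ has norm $O(e^{\nu T/4})$ on $C^{N_0}(Y)$.

Suppose that $\Gamma_n=\{w=f_n(y)\}$, with $\|f_n\|_{C^{N_0}}$ small in terms of $T$. Only the part of $\Gamma_n$ with $y$ near $\kappa^0_{-T}Y$ is mapped over $\Sigma_3$. Its image is the graph of
\[
f_{n+1}=\big(f_nG(\cdot,f_n)+O_T(\epsilon)\big)\circ F_n^{-1},\qquad F_n=F(\cdot,f_n)+O_T(\epsilon).
\]
The map $F_n^{-1}$ is $C^{N_0}$-close to $\kappa^0_{-T}$. Therefore
\[
\|f_{n+1}\|_{C^{N_0}}\le Ce^{-\nu T/4}\|f_n\|_{C^{N_0}}+C_T\epsilon,
\]
with $C$ independent of $T$. Choose $T$ with $Ce^{-\nu T/4}\le\frac12$ and induct from $f_0=0$.
\end{proof}

Over $\Sigma_3$ put $\Phi_n=\Phi-\zeta_1(w)f_n(y)|\xi|$, where $\zeta_1$ is a fixed cut-off equal to $1$ near $0$. Then $\Phi_n-\Phi=O(\epsilon)$ in $C^{N_0}$, and $\Phi_n$ vanishes exactly on $\Gamma_n$, and simply. Consequently,
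\begin{equation}\label{div}
\text{if $\sya$ is supported over $\Sigma_2$ and $\sya|_{\Gamma_n}=0$, then }\sya=\syb\,\Phi_n,\quad\|\syb\|_{C^{N_0-1}}\le C\|\sya\|_{C^{N_0}} .
\end{equation}
Cut off $\Phi_n$ and $\Phi$ outside $\Sigma_2$, and define
\[
\tn u_n=\|u\|_{k-1}+\|\Op(\Phi_n)u\|_{k-1}\le C\|u\|_k .
\]
We write $\tn u$ for the norm defined with $\Phi$, and $A_n=A(t_{n+1},t_n)$.

\subsection{Contraction up to a compact error}

\begin{lemma}\label{l:two}
Let $T$ be large.
\begin{enumerate}
\item[(a)] For small $\epsilon$, $\ \|\Op(\Phi_{n+1})A_nu\|_{k-1}\le\frac12\|\Op(\Phi_n)u\|_{k-1}+C\|u\|_{k-1}$.
\item[(b)] There is a sequence $\gamma_j\to0$ such that for each $j$, if $\epsilon$ is small in terms of $j$,
\[
\|A(t_{n+j},t_n)u\|_{k-1}\le\gamma_j\tn u_n+C_j\|u\|_{k-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply \eqref{eg1} to $\sya=\Phi_{n+1}$. The symbol $\sya'$ is supported over $\Sigma$ and vanishes on $\Gamma_n$, so $\sya'=\syb\,\Phi_n$. By (G3) and Lemma~\ref{l:graph}, $|\syb|\le Ce^{-\nu T}+C_T\epsilon\le\frac13$. Hence $\|\Op(\syb)v\|_{k-1}\le\frac12\|v\|_{k-1}+C\|v\|_{k-2}$, and (a) follows.

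(b) We may assume that $j$ is large. By \eqref{eg1} it suffices to bound $\|\Op(\sya_j)v\|_{L^2}$, where
\[
v=(1-\Delta_X)^{p/2}u,\qquad \sya_j=|\xi|^{-p}\,(\chi|\xi|^p)\circ\kappa_{t_{n+j},t_n}.
\]
Suppose first that $g=g_0$. By (G1), the restriction of $\sya_j$ to $\Gamma^u$ is bounded uniformly in $j$. It is supported near $\Gamma$, in a set where $|\phi|\le\delta_j$, with $\delta_j\to0$. Fix a cut-off $\zeta_2\ge0$ of degree $0$, equal to $1$ near $\Gamma$, and supported where $\Phi$ is real and $\{\Phi,\phi\}>0$. Put $\syb_j=\zeta_2\,\delta_j\arctan(\phi/\delta_j)$. Then $|\syb_j|\le C\delta_j$ and
\[
\{\Phi,\syb_j\}=\frac{\zeta_2\{\Phi,\phi\}}{1+\phi^2/\delta_j^2}+O(\delta_j).
\]
So there are $C,C'$ independent of $j$ for which $C\{\Phi,\syb_j\}+C'\delta_j$ is positive everywhere and exceeds $\sya_j^2$ on $\Gamma^u$. By compactness, for a large $C_j$,
\begin{equation}\label{unc}
\sya_j^2<C\{\Phi_n,\syb_j\}+C'\delta_j+C_j|\Phi_n|^2|\xi|^{-2}\qquad\text{on }S^*X,
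\end{equation}
where for the moment $\Phi_n=\Phi$. The inequality is strict, so it remains true for all small $\epsilon$ and all $n$.

Apply G\aa rding's inequality to \eqref{unc}. The symbol $\Phi_n$ is real on $\supp\syb_j$, and $\|\Op(\syb_j)v\|\le C\delta_j\|v\|+C_j\|v\|_{H^{-1}}$. Expanding the commutator gives
\[
\big|\langle[\Op(\Phi_n),\Op(\syb_j)]v,v\rangle\big|\le C\delta_j\tn u_n^2+C_j\tn u_n\|u\|_{k-2}.
\]
The last term of \eqref{unc} and the remainders contribute at most $C_j(\|\Op(\Phi_n)v\|_{H^{-1}}^2+\|v\|_{H^{-1/2}}^2)$. By interpolation this is at most $C_j\tn u_n\|u\|_{k-2}$. We obtain (b) with $\gamma_j=C\delta_j^{1/2}$.
\end{proof}

Iterate (a) and insert (b), with $\gamma_0=1$:
\[
\tn{A(t_{n+j},t_n)u}_{n+j}\le\Big(\gamma_j+2^{-j}+C\sum_{i<j}2^{i-j}\gamma_i\Big)\tn u_n+C_j\|u\|_{k-2}.
\]
The bracket tends to $0$. Fix $j$ for which it is at most $\frac12$, replace $T$ by $jT$, and relabel. Then
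\begin{equation}\label{LY}
\tn{A_nu}_{n+1}\le\tfrac12\tn u_n+C\|u\|_{k-2}.
\end{equation}

\subsection{The use of mode stability}
If $\mu=0$, put $e_n=J_{t_n}(\chi,0)$. If $\mu^2>0$, put $e_n=0$. In both cases $A_ne_n=e_{n+1}$. Write $e$ for this vector when $g=g_0$.

\begin{proposition}\label{p:decay}
There are $\alpha,C>0$, independent of small $\epsilon$, such that for every $u\in H^{k-1/2}$ there is a constant $c$ with $|c|\le C\tn u_0$ and
\[
\tn{A(t_n,s)u-ce_n}_n\le Ce^{-\alpha n}\tn u_0 .
\]
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the completion of $C^\infty(X)$ under $\tn\cdot$, regarded as a real space and then complexified. Let $A^0=A^0(T)$. The space $\mathcal B$ embeds compactly in the space with norm $\|\cdot\|_{k-2}$, and \eqref{LY} gives $\tn{(A^0)^ju}\le2^{-j}\tn u+C_j\|u\|_{k-2}$. Hennion's theorem \cite{He} says that these two properties bound the essential spectral radius of $A^0$ on $\mathcal B$ by $\frac12$.

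So the spectral projection $\Pi$ for the spectrum of modulus at least $1$ has finite rank, and $\Pi(C^\infty)=\Pi\mathcal B$. By (MS), $(A^0)^j\Pi u$ converges to a multiple of $e$ for every smooth $u$. On a finite dimensional space where all eigenvalues have modulus at least $1$, a convergent orbit is constant. Hence $\Pi u=\ell(u)e$ for a bounded functional $\ell$, and for some $\vartheta\in(\frac12,1)$
\begin{equation}\label{gap}
\tn{(A^0)^j(u-\ell(u)e)}\le C\vartheta^j\tn u .
\end{equation}

Now let $g$ be an $\epsilon$-perturbation and $\tn u_n=1$. Put $u'=(1-\epsilon^2\Delta_X)^{-1}u$. Then $\|u-u'\|_{k-2}\le\epsilon$, $\|u'\|_k\le C/\epsilon$ and $\tn{u'}_n\le C$. Since $\Phi-\Phi_n=O(\epsilon)$, also $\tn{u'}\le C$. Let $v=u-\ell(u')e_n$. By \eqref{close} and \eqref{gap},
\[
\|A(t_{n+i},t_n)v\|_{k-2}\le C\vartheta^i+C_i\epsilon .
\]
Iterating \eqref{LY} now gives
\[
\tn{A(t_{n+j},t_n)v}_{n+j}\le C2^{-j}+C\sum_{i<j}2^{i-j}\vartheta^i+C_j\epsilon\le\tfrac12,
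\]
if $j$ is large and then $\epsilon$ is small. Thus $j$ steps halve the norm, after we subtract a multiple of $e_n$ bounded by that norm. Repeat this. The subtracted multiples are bounded by a geometric series, and $c$ is their sum.
\end{proof}

Let $\psi$ be a solution with $E_k[\psi](s)=1$. If $\mu=0$, subtract its mean at time $s$. By Poincar\'e's inequality its data extend to $X$ with $u=J_s(\psi,\pi)$ satisfying $\|u\|_k\le C$. Put $u_0=u-ce_0$ and $u_{n+1}=A_nu_n$. Then
\begin{equation}\label{un}
u_n=J_{t_n}\chi(\psi-c,\pi)\quad(n\ge1),\qquad\|u_0\|_k\le C,\qquad\tn{u_n}_n\le Ce^{-\alpha n}.
\end{equation}
With finite time estimates this proves \eqref{decay}, with rate $\alpha/T$. \qed

\section{Proof of the boundedness and Morawetz estimates of Theorem~\ref{T1}}\label{s:energy}

\subsection{The multiplier}
By \eqref{un} and the next lemma, a multiplier needs a sign only on $\Gamma_n$.

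\begin{lemma}\label{l:gar}
Let $\sya$ be real of degree $2k-1$, supported over $\Sigma_2$, and nonnegative on $\Gamma_n$. Then
\[
Q(\sya,u)\ge-C\|\sya\|_{C^{N_0}}\|u\|_k\tn u_n .
\]
\end{lemma}

\begin{proof}
Extend $\sya|_{\Gamma_n}$ to be independent of $w$, and multiply by $\zeta_1(w)$. This gives a symbol $\tilde\sya\ge0$, and $\sya=\tilde\sya+\syb\,\Phi_n$ by \eqref{div}. Use the sharp G\aa rding inequality for $\tilde\sya$, and Cauchy--Schwarz for $\Op(\syb)\Op(\Phi_n)$.
\end{proof}

For $z\in\Gamma_n$ put
\[
W_n(z)=\frac{|\kappa_{s,t_n}z|}{|z|},\qquad B_n=\sup_{\Gamma_n\cap T^*\Sigma}W_n^{-1}\le B(t_n,s).
\]
We claim that for every $\eta>0$, if $\epsilon$ is small,
\begin{equation}\label{W}
|\log W_n|\le C_\eta+\eta n,\qquad\|\log W_n\|_{C^{N_0}}\le C_\eta e^{\eta n}.
\end{equation}
Indeed, fix a large $j$. In the coordinate $y$, the backward map $\Gamma_{n+j}\to\Gamma_n$ is $O_j(\epsilon)$-close to $\kappa^0_{-jT}$ in $C^{N_0}$. By (G1) and (G4), it changes $\log|\xi|$ by at most $\eta j$, its first derivative is at most $e^{\eta j/(2N_0)}$, and its higher derivatives are bounded. The chain rule gives \eqref{W}.

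From now on $\eta$ may be multiplied by a fixed factor from line to line. Since $\alpha$ does not depend on $\epsilon$, we can keep $\eta\le\alpha/10$ throughout.

On $\Gamma_n$ define
\[
\sya_n=\tilde\chi\,(W_n|\xi|)^{2k-1},
\]
and extend it as in the proof of Lemma~\ref{l:gar}. Then $\|\sya_n\|_{C^{N_0}}\le Ce^{\eta n}$. The quantity $W_n|\xi|$ is constant along rays, so for $j\ge1$
\begin{equation}\label{transport}
(\chi^2\sya_{n+j})\circ\kappa_{t_{n+j},t_n}=(\chi^2\circ\kappa_{t_{n+j},t_n})\,\sya_n\le\sya_n\qquad\text{on }\Gamma_n .
\end{equation}
Put $Q_n=Q(\sya_n,u_n)$. By \eqref{eg2}, \eqref{un}, \eqref{transport} and Lemma~\ref{l:gar},
\begin{equation}\label{mono}
Q_{n+1}\le Q_n+Ce^{(\eta-\alpha)n}\|u_n\|_k,\qquad Q_0\le C .
\end{equation}
On $\Gamma_n$ we also have $\tilde\chi|\xi|^{2k-1}\le Ce^{\eta n}\sya_n$. For $n\ge1$, $J_{t_n}^{-1}u_n$ is supported where $\tilde\chi=1$. So Lemma~\ref{l:gar} gives
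\begin{equation}\label{coer}
\|u_n\|_k^2\le Ce^{\eta n}\big(Q_n+Ce^{(\eta-\alpha)n}\|u_n\|_k\big).
\end{equation}
By \eqref{mono} and \eqref{coer}, the number $X_n=\max_{i\le n}e^{-\alpha i/4}\|u_i\|_k$ satisfies $X_n^2\le C(1+X_n)$. Hence it is bounded, and
\begin{equation}\label{Qb}
|Q_n|\le C,\qquad e^{\eta n}\|u_n\|_k\tn{u_n}_n\le Ce^{-\alpha n/2}.
\end{equation}

\subsection{The upper bound}
Choose a cut-off $0\le\chi_n(r)\le1$ equal to $1$ on $\Sigma$ and supported within distance $\frac\delta2e^{-\eta n}$ of $\Sigma$, with $\eta$ as in \eqref{W}. The Lipschitz bound in \eqref{W} gives $W_n^{-1}\le CB_n$ on $\Gamma_n\cap\supp\chi_n$. Thus
\begin{equation}\label{low}
B_n^{1-2k}\chi_n^2|\xi|^{2k-1}\le C\sya_n\qquad\text{on }\Gamma_n .
\end{equation}
Both $B_n^{1-2k}$ and $\|\chi_n\|_{C^{N_0}}$ are $O(e^{\eta n})$. Therefore Lemma~\ref{l:gar} and \eqref{Qb} give
\begin{equation}\label{upper}
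B_n^{1-2k}E_k[\psi](t_n)\le C\,Q\big(B_n^{1-2k}\chi_n^2|\xi|^{2k-1},u_n\big)+Ce^{-\alpha n/2}\le CQ_n+C\le C .
\end{equation}
For general $t$, start from the time $s'\in[s,s+T)$ for which $t-s'$ is a multiple of $T$. Since $E_k(s')\le CE_k(s)$ and $B(t,s')\sim B(t,s)$, the upper bound in \eqref{twosided} follows.

\subsection{The Morawetz estimate}
Let $0\le\zeta(r)\le1$ equal $1$ on $\Sigma'$ and vanish near $[R^-,R^+]$. By (G1) there is a $j$ such that every point of $\Gamma^u\cap\supp\zeta$ has left $\Sigma_3$ after time $jT$. For small $\epsilon$, \eqref{transport} therefore improves to
\[
\sya_n-(\chi^2\sya_{n+j})\circ\kappa_{t_{n+j},t_n}\ge\zeta^2\sya_n\qquad\text{on }\Gamma_n .
\]
Use \eqref{eg2} and \eqref{low}, and argue as for \eqref{upper}. This gives
\[
B(t_n,s)^{1-2k}E_k'[\psi](t_n)\le C(Q_n-Q_{n+j})+Ce^{-\alpha n/2}.
\]
The sum over $n$ telescopes and is bounded by \eqref{Qb}. Apply this with each starting time $s'\in[s,s+T)$ and integrate in $s'$. We obtain \eqref{mor}.

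\subsection{The lower bound}
This is the argument of \cite{S}. Fix $s\le t$ and a point $z$ over $\Sigma^\circ$. Take smooth wave packets $u^i$ with $\|u^i\|_k=1$ and $\|u^i\|_{k-1}\to0$, concentrating in $S^*X$ at the direction of $\kappa_{s,t}z$. Let $\psi^i$ have data $J_s^{-1}u^i$. Then $E_k[\psi^i](s)\le C$. Apply \eqref{eg2} to $|\xi|^{2k-1}$ times a cut-off supported in $\Sigma^\circ$ and equal to $1$ at the base point of $z$. It gives
\[
\liminf_iE_k[\psi^i](t)\ge C^{-1}\big(|z|/|\kappa_{s,t}z|\big)^{2k-1}.
\]
Here $C$ comes only from the equivalence of norms, since the errors vanish as $i\to\infty$. Taking the supremum over $z$ completes the proof of Theorem~\ref{T1}. \qed

\section{Proof of Theorem~\ref{T2}}\label{s:T2}

(i) Comparing \eqref{upper} with the lower bound in \eqref{twosided} gives $B(t_n,s)\le CB_n$. So it suffices to consider rays which end on $\Gamma_n\cap T^*\Sigma$. By Lemma~\ref{l:graph}, these stay $O(\epsilon)$-close to $\Gamma^u$. By (G5), $|h|+|m|\sim|\xi|$ along them, and $|h|\sim|\xi|$ if $\Delta_{\max}>a^2$. Hamilton's equations give
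\[
|dh/dt|\le C\|\partial_tg\|_{C^0}|\xi|,\qquad|dm/dt|\le C\|\partial_\varphi g\|_{C^0}|\xi| .
\]
Gr\"onwall's inequality proves (i).

(ii) Take the circular orbit of (G5): $r=r_0$, $\theta=\pi/2$, $\xi_r=\xi_\theta=0$, with $\omega=\Omega m$. Let $\chi_0(r,\theta)$ equal $1$ near this circle and vanish near the axis. Subtract $b(t)\chi_0\sin(\varphi-\Omega t)\partial_\varphi$ from the shift of $g_0$. The new metric has the stated form, and near the circle
\[
h=h_0+b(t)\,m\sin(\varphi-\Omega t).
\]
Hamilton's equations have a solution with the same $r,\theta,\xi_r,\xi_\theta$, with $\varphi=\Omega t+\pi$, and with $dm/dt=b(t)m$. This gives the lower bound. If $\Delta_{\max}=a^2$ we can take $\Omega=0$. \qed

\section{Proof of Theorem~\ref{T3}}\label{s:T3}

\subsection{Reduction to a circle map}
We use the persistence theorem for $j$-normally hyperbolic manifolds \cite[Theorem 4.1]{HPS}, as in \cite{WZ,D15}, with a large fixed $j$. By (G4), it gives a conic neighbourhood $\mathcal V$ of $\Gamma$ with the following property. For a stationary $\epsilon$-perturbation $g$, the orbits which stay in $\mathcal V$ for all time form a normally hyperbolic $C^j$ cone $\Gamma_g$, which is $C^j$-close to $\Gamma$. It depends continuously on $g$. Adding a parameter as a variable shows that it is also $C^j$ in smooth families.

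In particular $\Gamma_g$ is symplectic, and by (G5) the set $Z_g=\Gamma_g\cap\{h=0\}$ is the cone over a torus. Define
\[
\mathcal O=\{g:\text{the flow on }Z_g/\R_+\text{ has a hyperbolic attracting closed orbit}\}.
\]
This set is open.

Given a smooth path $g_\tau$, move $\Gamma_{g_\tau}$ with the velocity field $V_\tau$ which is symplectically orthogonal to it. The resulting maps $\Psi_\tau$ are homogeneous. They are symplectic by Cartan's formula, because the contraction of the symplectic form with $V_\tau$ vanishes on $T\Gamma_{g_\tau}$. The Hamilton field of $h_\tau$ is tangent to $\Gamma_{g_\tau}$, so $dh_\tau(V_\tau)=0$. Hence
\begin{equation}\label{var}
\partial_\tau(h_\tau\circ\Psi_\tau)=(\partial_\tau h_\tau)\circ\Psi_\tau .
\end{equation}
Using the segment from $g_0$ to $g$, we regard $h|_{\Gamma_g}$ as a Hamiltonian on $\Gamma$ close to $\omega$.

By (G5), there are homogeneous action-angle coordinates $(x_1,x_2,I_1,I_2)$ on $\Gamma$ near $Z_0$, with $I_2=|m|$ and $\partial\omega/\partial I_1>0$. In these coordinates
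\[
h=\mathsf e\,\big(I_1+v(x_1,x_2)I_2\big),\qquad \mathsf e>0 .
\]
On $Z_g$ the motion is therefore
\[
\frac{dx_2}{dx_1}=v,\qquad\frac{d\log I_2}{dx_1}=-\partial_{x_2}v .
\]
Let $\mathcal P:\R\to\R$ be the return map for $x_2$ as $x_1$ goes from $0$ to $2\pi$. One return multiplies $I_2$ by $1/\mathcal P'(x_2)$.

So if $g\in\mathcal O$ and the attracting orbit $\gamma$ has period $t_\gamma$, then one period multiplies $\xi$ by $e^{\beta_0t_\gamma}$ for some $\beta_0>0$. This proves the bound on $B$ in (i). The rest of (i) follows from \eqref{twosided} and the uniform boundedness principle.

\subsection{Density}
Multiply the lapse of $g$ by $1+\tau\chi_0(x)$, with $\chi_0\ge0$. Then $\partial_\tau h=\chi_0\mathcal N|\xi|_{\bar g}$. By \eqref{var}, $\partial_\tau v\ge0$, with strict inequality where $\chi_0>0$. We make three arbitrarily small changes of this kind.

First take $\chi_0=1$, so that $\partial_\tau\mathcal P_\tau>0$. The rotation number of such a family is continuous, and is strictly increasing at any parameter where it is irrational \cite[\S11.1]{KH}. We may therefore assume that it is a rational number $j_1/j_2$. Then the periodic function
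\[
D(x)=\mathcal P^{j_2}(x)-x-2\pi j_1
\]
has a zero.

Second, suppose that $D\equiv0$, and fix one closed orbit. The projection of $Z_g/\R_+$ to $X$ has rank $2$ somewhere. So we can choose $\chi_0$ to vanish near the projection of that orbit and to be positive under another point of $Z_g$. The fixed orbit survives the perturbation, so $D_\tau$ still has a zero. Also $\partial_\tau D_\tau>0$ at some point. We may therefore assume that $D$ has a zero and $D\not\equiv0$.

Third, take $\chi_0=1$ again. Since $\partial_\tau D_\tau>0$, the function $D_\tau$ takes both signs for all small $\tau$ of a suitable sign. By Sard's theorem its zeros are simple for almost every $\tau$. One of them then has $D_\tau'<0$, which gives a hyperbolic attracting closed orbit. Hence $\mathcal O$ is dense.

\subsection{Growth of smooth solutions}
Fix $g\in\mathcal O$. For $\lambda>0$ let
\[
L_\lambda=e^{-\lambda t}(\Box_g-\mu^2)e^{\lambda t},
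\]
acting on functions of $x$.

\begin{lemma}\label{l:lag}
For all large $\lambda$ there is a $v\in H^1(\Sigma)$ with $L_\lambda v\in C^\infty(\Sigma)$ and $v\notin C^\infty(\Sigma)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a Lagrangian cone.} Inside $\Gamma_g/\R_+$ both multipliers of $\gamma$ equal $e^{-\beta_0t_\gamma}$. One is along the torus, and the other is that of the transversal coordinate $h/|\xi|$. Thus $\gamma$ is a sink in $\Gamma_g/\R_+$. In $S^*X$ it is hyperbolic, with a smooth two-dimensional unstable manifold.

A point of the local unstable manifold which is not on $\gamma$ cannot lie in $\Gamma_g$, because $\gamma$ is a sink there. So its future orbit leaves $\mathcal V$. Its past orbit stays in $\mathcal V$, so for small $\epsilon$ the exit point is close to $\Gamma^u\cap\partial\mathcal V$, by compactness. By (G1) and \eqref{causal}, the orbit then leaves $\Sigma_3$ and never returns. A compact fundamental domain leaves in bounded time. Hence the part $\mathcal S$ of the unstable manifold over $\Sigma_3$ is a compact embedded surface with boundary.

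On the cone $\mathcal C$ over $\mathcal S$ we have $|\xi|\to0$ as $t\to-\infty$. The canonical one-form is invariant, and the backward flow on $\mathcal S$ has bounded derivative. So this form vanishes on $\mathcal C$, and $\mathcal C$ is Lagrangian. For the same reason $h=0$ on $\mathcal C$.

\emph{Step 2: the transport operator.} Near $\mathcal C$ the principal symbol of $L_\lambda$ is an elliptic multiple of $h$. Let $v$ be a Lagrangian distribution associated with $\mathcal C$, with principal symbol $\sya$. By \cite[Theorem 25.2.4]{Ho}, the order of $L_\lambda v$ is only one higher than that of $v$, and its principal symbol is an elliptic multiple of $(\nabla+\lambda)\sya$. Here $\nabla$ is differentiation along the flow, with a zeroth order term independent of $\lambda$. On symbols $|\xi|^\varsigma\sya_0$, where $\varsigma\in\mathbb C$ and $\sya_0$ is a section of a line bundle over $\mathcal S$, this operator acts as
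\[
\mathcal T_\varsigma=\nabla+\lambda+\varsigma\,\frac{d}{dt}\log|\xi| .
\]

We claim that $\mathcal T_\varsigma^{-1}$ is meromorphic in $\varsigma$ as an operator on $C^\infty(\mathcal S)$. Restrict $\varsigma$ to a bounded set. On sections vanishing to a high order $i_0$ on $\gamma$, the inverse is given by integration along past orbits. The integral converges with all derivatives, since these orbits approach $\gamma$ exponentially. On jets of order less than $i_0$ along $\gamma$, the operator is triangular. Its diagonal entries are scalar first order operators on the circle, with monodromy $c_ie^{-(\lambda+\varsigma\beta_0)t_\gamma}$, where $c_i\neq0$ does not depend on $\lambda$ or $\varsigma$. Such an operator is invertible unless its monodromy is $1$. This proves the claim.

The entry $i=0$ produces a pole $\varsigma_0$ with $\operatorname{Re}\varsigma_0=-\lambda/\beta_0+O(1)$. The leading Laurent coefficient there gives a section $\sya_0\neq0$ with $\mathcal T_{\varsigma_0}\sya_0=0$. It does not vanish identically near $\gamma$, since all orbits in $\mathcal S$ come from $\gamma$.

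\emph{Step 3: the construction.} For any $\varsigma'$, $i$ and $\syb_0$, the equation $(\nabla+\lambda)\sya=|\xi|^{\varsigma'}(\log|\xi|)^i\syb_0$ is solved by
\[
\sya=i!\operatorname*{Res}_{\varsigma=\varsigma'}\ (\varsigma-\varsigma')^{-i-1}|\xi|^\varsigma\,\mathcal T_\varsigma^{-1}\syb_0 .
\]
This is $|\xi|^{\varsigma'}$ times a polynomial in $\log|\xi|$. Start from the symbol $|\xi|^{\varsigma_0}\sya_0$, remove the errors at the degrees $\varsigma_0-1,\varsigma_0-2,\dots$ in turn, and sum asymptotically. We get a distribution $v$ on $\Sigma_3^\circ$ with $L_\lambda v$ smooth. It is singular in $\Sigma$ because $\sya_0\not\equiv0$ near $\gamma$. It lies in $H^1(\Sigma)$ for large $\lambda$ because $\operatorname{Re}\varsigma_0\to-\infty$.
\end{proof}

Suppose that for some $\lambda_0>0$ every smooth solution has $E_j[\psi](t)=O(e^{\lambda_0t})$ for every $j$. Take $\lambda>\lambda_0$ as in Lemma~\ref{l:lag}, and larger than the exponential growth rate allowed by the elementary energy estimate. Let $\psi$ be the solution with smooth data $(0,L_\lambda v/g^{tt})$. Then
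\[
v'=\int_0^\infty e^{-\lambda t}\psi(t)\,dt
\]
is smooth, and integration by parts gives $L_\lambda v'=L_\lambda v$. So $e^{\lambda t}(v-v')$ is a finite energy solution of \eqref{KG}. By the choice of $\lambda$ it vanishes. Hence $v$ is smooth, a contradiction.

For each integer $\lambda_0$ there is thus a $j$ such that the data with $E_j[\psi](t)=O(e^{\lambda_0t})$ form a proper subspace of $C^\infty(\Sigma)^2$. This subspace is a countable union of closed sets, so it is meagre. Taking the union over $\lambda_0$ proves (ii). \qed

\appendix
\section{Geodesic flow of Kerr--de Sitter: proof of Proposition~\ref{p:geo}}\label{s:app}

A dot denotes the derivative along half the Hamilton field of \eqref{dual}. On the future null cone $\dot t\sim|\xi|$, and $\omega,m,\mathcal K$ are conserved. With $x=\cos\theta$ we have
\[
\dot r^2=R(r),\quad\ddot r=\tfrac12R'(r),\qquad\dot x^2=\Theta(x),\quad\ddot x=\tfrac12\Theta'(x),
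\]
where
\begin{equation}\label{RT}
R=K^2-\Delta\mathcal K=c_4r^4+c_2r^2+2M\mathcal Kr-a^2c_0,\qquad\Theta=c_0+c_2x^2-a^2c_4x^4,
\end{equation}
and
\[
c_4=\omega^2+\frac{\mathcal K}{l^2},\qquad c_2=-\Big(1-\frac{a^2}{l^2}\Big)\mathcal K-2a\omega(\Xi m-a\omega),\qquad c_0=\mathcal K-(\Xi m-a\omega)^2 .
\]

If $\mathcal K>0$, then $R>0$ just beyond both horizons. The roots of $R$ sum to zero, so $R$ has either no root or two roots in $[r_+,\bar r_+]$, counted with multiplicity. A root at an endpoint is simple, since there $K=0$ and $R'=-\Delta'\mathcal K$. If $\mathcal K=0$, then $|\dot r|=|\omega|\rho^2$.

\subsection*{Proof of (G1) and (G2)}
The conserved quantity $I=(\omega^2+m^2+\mathcal K)^{1/2}\le C|\xi|$ vanishes only on the set $\mathcal L$ of future directed conormals to the horizons. On $\mathcal L$, \eqref{dual} gives the redshift
\[
\frac{d}{dt}\log|\xi|=-\frac{|\Delta'|}{2(r^2+a^2)}<0 .
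\]
So for small $c>0$, a past orbit which enters $\{I<c|\xi|\}$ stays there, tends to $\mathcal L$, and has $|\xi|\to\infty$. The set $\Gamma^u$ consists of the remaining points. It is closed, and $|\xi|\sim I$ on it.

A past orbit in $\Gamma^u$ has infinite parameter length and stays over $\Sigma_4$. By the count of roots, $R$ must have a double root $r_0\in(r_+,\bar r_+)$, and $r\to r_0$ monotonically. By Dini's theorem the convergence is uniform on the compact set $\Gamma^u/\R_+$. Put $\Gamma=\Gamma^u\cap\{r=r_0\}$.

Near $\Gamma^u$, let $r_0(\omega,m,\mathcal K)$ be the nondegenerate local minimum of $R$. Write
\[
R-R(r_0)=q^2,\qquad q=(r-r_0)\sqrt{R_1},\quad R_1>0 .
\]
Then $\dot r=q$ on $\Gamma^u$, and $\ddot r=q\,\partial_rq$ gives
\begin{equation}\label{pm}
(\dot r\mp q)^{\textstyle\cdot}=\mp\,\partial_rq\,(\dot r\mp q),\qquad\partial_rq=\sqrt{R_1}>0\ \text{ on }\Gamma .
\end{equation}
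Conversely, a point near $\Gamma$ with $\dot r=q$ has $r\to r_0$ in the past, so it lies in $\Gamma^u$.

Near $\Gamma$ we have $\dot r=\Delta\xi_r$. On $\Gamma$ we have $\partial_r\omega=-d\xi_r/dt=0$, and hence $\partial_rr_0=0$. So $\phi=r-r_0$ satisfies $\{\dot r-q,\phi\}=\Delta>0$ on $\Gamma$. It follows that $\Gamma$ is symplectic of codimension two, and that $\dot r-q$ is a defining function of $\Gamma^u$ near $\Gamma$. By \eqref{pm} and the flow, it is a defining function near all of $\Gamma^u$. Take
\[
\Phi=\zeta_0(\dot r-q)+i(1-\zeta_0)|\xi|,
\]
where the cut-off $\zeta_0$ equals $1$ near $\Gamma^u$ and has small support.

\subsection*{Proof of (G3)}
We have $\frac d{dt}(|\xi|^p\Phi)=-\mathsf w\,|\xi|^p\Phi$ with $\mathsf w$ smooth of degree $0$. Along every past orbit, $\int_{-t}^0\operatorname{Re}\mathsf w\to+\infty$. On $\Gamma^u$ this follows from \eqref{pm} and $|\xi|\sim I$. Off $\Gamma^u$ it holds because $|\xi|^p|\Phi|\sim|\xi|^{p+1}\to\infty$ near $\mathcal L$. The set $S^*\Sigma_4$ is compact and past invariant, so the integral exceeds $1$ within a uniformly bounded time. Concatenating such intervals gives (G3).

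\subsection*{Proof of (G4)}
Suppose that $d\omega|_\Gamma$ and $dm|_\Gamma$ are dependent at a point of $\Gamma$. Then $x$ is constant along its orbit, so $\Theta(x)=\Theta'(x)=0$. If $x\ne0$, then $c_2\ge0\ge c_0$, and \eqref{RT} gives $R>0$ for all $r>0$, which is impossible. So $x=0$ and $c_0=0$, and $R(r_0)=0$ forces $c_2<0$. The orbit is circular and equatorial. Its linearized flow in $\Gamma$ is bounded, since it consists of rotation, dilation and the oscillation $\ddot x=c_2x$.

On the closure of any other orbit in $\Gamma$, the forms $d\omega$ and $dm$ are independent. They are invariant, and their common kernel is spanned by the two invariant Hamilton fields. The linearized flow therefore grows at most linearly. By compactness and subadditivity, $\|d\kappa^0_t|_{T\Gamma}\|\le C_\eta e^{\eta|t|}$ for all $\eta>0$. Together with \eqref{pm}, this gives $j$-normal hyperbolicity for all $j$.

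The quotient $T\Gamma^u/T\Gamma$ contracts towards the past. So for a large $t_1$ we have $\|d\kappa^0_{-t_1}|_{T\Gamma^u}\|<e^{\eta t_1}$ on $\Gamma$, and hence near $\Gamma$. By (G1) and the chain rule, the $C^j$ norm of $\kappa^0_{-t}$ on $\Gamma^u/\R_+$ is $O(e^{j\eta t})$. Since $\eta$ is arbitrary, (G4) follows.

\subsection*{Proof of (G5)}
On $\{\theta=\pi/2,\ \xi_\theta=0,\ \dot r=0,\ m=1\}$ we have
\[
\omega=\frac{\Xi(a+\sqrt\Delta)}{r^2+a^2+a\sqrt\Delta}.
\]
This function increases on entering $(r_+,\bar r_+)$ from either end. Its interior maximum is a circular orbit.

If $\omega=0$, then $R=a^2\Xi^2m^2-\Delta\mathcal K$. A double root must be the maximum point of $\Delta$, with $\mathcal K=a^2\Xi^2m^2/\Delta_{\max}$. In particular $m\ne0$, and the time orientation fixes the sign of $m$. The remaining condition is
\[
\Delta_\theta\xi_\theta^2=\Xi^2m^2\Big(\frac{a^2}{\Delta_{\max}}-\frac1{\Delta_\theta\sin^2\theta}\Big).
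\]
Subextremality implies $a^2<l^2$ \cite[Section 3]{M1}. So $\Delta_\theta\sin^2\theta$ decreases strictly from $1$ to $0$ as $x^2$ goes from $0$ to $1$. For fixed $m$, the solution set in the $(\theta,\xi_\theta)$ plane is therefore empty if $\Delta_{\max}>a^2$. It is the single point $(\pi/2,0)$ if $\Delta_{\max}=a^2$. It is a smooth closed curve around that point if $\Delta_{\max}<a^2$.

In the last case the angle $\varphi$ completes the curve to a torus. The torus contains no circular equatorial orbit, so $d\omega$ and $dm$ are independent along it. Its projection to $X$ has rank $2$ where $\xi_\theta\neq0$. Finally, $\omega$ and $m$ take the same values on $\Gamma^u$ as on $\Gamma$. \qed

\end{document}
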